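# On the Compatibility of EFX and Maximin Shares for Subadditive Valuations

Claude

*Autonomous unpublished manuscript*

## Abstract

An allocation of indivisible items may be called fair because agents have little envy, or because every agent receives her share. We ask whether both requirements can be met at once. *Envy-freeness up to one item* (EF1) is known to be compatible with a constant fraction of the *maximin share* (MMS) for submodular valuations. For XOS and subadditive valuations, the best known fraction was $1/n$.

We show that every instance with subadditive valuations has a partial allocation that is exactly *envy-free up to any item* (EFX) and $\frac1{1350}$-MMS. It also has a complete allocation that is exactly EF1 and $\frac1{1350}$-MMS. Both results hold for the stronger anyprice share. With a smaller constant for the share, the allocations also attain $\frac1{12}$ of the maximum Nash welfare. For general monotone valuations no such guarantee is possible, even in instances that have an exact MMS allocation.

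## 1 Introduction

When $m$ indivisible items are divided among $n$ agents, an agent can judge the outcome in two ways. She can compare her bundle with the bundles of the others, or with a benchmark computed from her own preferences. One test may pass while the other fails badly. This paper asks whether a single allocation can pass both.

**Resource allocation problems.** Each agent $i$ has a monotone valuation $v_i$ over sets of items. The usual classes, in increasing generality, are additive, submodular, XOS (maxima of additive functions), and subadditive. An allocation gives the agents disjoint bundles. A *complete* allocation assigns every item, while a *partial* one need not.

**Envy-based notions.** An allocation is EF1 if any envy disappears once some item is deleted from the envied bundle [LMMS04, B11]. It is EFX if deleting an arbitrary item suffices [CKM+19]. Complete EF1 allocations always exist. Complete EFX allocations can fail to exist already for submodular valuations [AMM+26], so exact EFX can only be required of partial allocations. That requirement is meaningful only together with a guarantee on the agents' values.

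**Share-based notions.** The maximin share of an agent is the value she secures by splitting the items into $n$ bundles and taking the worst one [B11]. An allocation is $\rho$-MMS if every agent gets a $\rho$ fraction of this value. Beyond additive valuations, even full envy-freeness says little about shares.

**Example 1.1.** Arrange $n^2$ items in a square grid. Every agent values a set by the largest number of its items that lie in one row. This valuation is XOS, and the maximin share is $n$. Giving each agent a column is envy-free, but gives everyone value $1$.

**Envy vs shares.** The following simultaneous guarantees were known.

- For additive valuations, there are partial EFX allocations and complete EF1 allocations that are $2/3$-MMS [AR25].
- For submodular valuations, Feige and Fine [FF26] found complete EF1 allocations that are $0.142$-MMS.
- For XOS and subadditive valuations, the best fraction known to be compatible with EF1 was $1/n$, which every complete EF1 allocation achieves [FF26].

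The gap is clearest for XOS valuations, where $4/17$-MMS allocations exist if envy is ignored [FG25]. We close it, up to a constant, for all subadditive valuations.

### 1.1 Our Results

We state the results for the anyprice share (APS) [BEF24], which is never smaller than the maximin share. The first concerns partial allocations.

**Theorem 1.** *For subadditive valuations, there is always a partial allocation that is EFX and $\frac1{1350}$-APS, and hence $\frac1{1350}$-MMS.*

To our knowledge, no constant fraction was known to be compatible with exact EFX even for submodular valuations. The theorem is optimal up to its constant, since no fraction above $1/2$ is feasible even for XOS valuations without envy constraints [GHS+22].

Efficiency can be added as a third requirement. An allocation is $\beta$-MNW if it attains a $\beta$ fraction of the maximum Nash welfare.

**Theorem 2.** *For subadditive valuations, there is always a partial allocation that is EFX, $\frac1{4500}$-APS, and $\frac1{12}$-MNW.*

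Both allocations can be completed. The completions satisfy EFL [BBMN18], a strengthening of EF1 that is also achieved in [FF26].

**Theorem 3.** *For subadditive valuations, there is always a complete allocation that is EFL (hence EF1), $\frac12$-EFX, and $\frac1{1350}$-APS. There is also one that is EFL, $\frac12$-EFX, $\frac1{4500}$-APS, and $\frac1{12}$-MNW.*

We have not optimized the constants. For EF1 with submodular valuations, the constant of [FF26] remains the better one.

Our last result shows that compatibility does not follow from the mere existence of allocations with good shares.

**Theorem 4 (Impossibility).** *Some instance with monotone valuations has a $1$-MMS allocation, but has no EF1 allocation, even a partial one, that is $\rho$-MMS for any $\rho>0$.*

**Computational remarks.** The proofs use the minimax theorem for a game of exponential size, as well as a fixed-point theorem. We do not obtain a polynomial-time algorithm.

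### 1.2 Our Techniques

**Partial allocations.** Our starting point is the method that Feldman, Mauras, and Ponitka [FMP24] use to reconcile EFX with Nash welfare, building on [CGH19, GHL+23]. They begin with valuable bundles, then shrink them and rematch the agents until the forbidden envy is gone. A bundle that has been shrunk always has a holder.

For subadditive valuations their analysis controls the product of the values. A share guarantee must protect every agent, including one whose bundle attracts many others. We therefore run the method on a larger family of disjoint sets, called *lots*. We recast it as deferred acceptance [GS62, HM05], which makes it monotone: extra lots hurt nobody, as in [KC82].

It remains to decide how many lots to prepare for each agent. New lots for one agent cut into the existing lots, and this can change who wants which lot. We resolve the circularity in three steps.

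1. Lots are won by random bids. A bid is likely to win a valuable set against any fixed competition of bounded total size. This step uses the sampling argument of Feldman, Fu, Gravin, and Lucier [FFGL13]. Li and Sun [LS26] prove a closely related bidding theorem.
2. The failures of different bids are dependent, but we show that widespread failure is exponentially unlikely. The proof adapts the ghost-sample argument of Vapnik and Chervonenkis [VC71]. Thus one fixed list of bids works for every way of dividing the number of bids among the agents.
3. We vary this division continuously over a simplex. Few lots are changing at any given point, and we leave those out. By monotonicity, the set of points at which an agent is served is then open. The KKM lemma gives a point at which all agents are served. This use of topology is in the spirit of Aharoni and Haxell [AH00].

**Complete allocations.** Here we follow [GHL+23, FMP24]. Agents first exchange their bundles for single unallocated items that they prefer. The envy-cycles procedure of [LMMS04] then assigns the rest.

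### 1.3 Related Literature

**Shares without envy constraints.** For subadditive valuations, $\Omega(1/\log\log n)$-MMS allocations exist [SS25, F25a]. Li and Sun [LS26] make further progress and list a constant factor as open. Theorem 1 implies such a factor, and its proof assumes no earlier share guarantee.

**Shares with envy constraints.** Feige's residual maximin share is compatible with EFL [F25b]. For submodular valuations, however, it can be as small as a $1/n$ fraction of the maximin share [FF26]. The proof in [FF26] takes a different route and analyzes envy-cycle elimination with a randomized order of items.

**Envy and Nash welfare.** Barman and Suzuki [BS24] obtain partial EFX allocations that are $1/2$-MNW for subadditive valuations. We use their theorem only for Theorem 2.

## 2 Model and Preliminaries

### 2.1 Our Model

The agents are $[n]$ and the items are $[m]$. Valuations are monotone and satisfy $v_i(\emptyset)=0$. A valuation is *subadditive* if $v_i(S\cup T)\le v_i(S)+v_i(T)$ for all $S,T$. We write $S-g$ for $S\setminus\{g\}$. For a nonnegative vector $p$, we write $p(S)$ for the sum of its entries over $S$, and $|p|$ for the sum of all its entries. The set $\mathbb N$ contains $0$.

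An allocation $X=(X_1,\dots,X_n)$ is:

- *$\alpha$-EFX* if $v_i(X_i)\ge\alpha\, v_i(X_j-g)$ for all $i,j$ and all $g\in X_j$, and *EFX* if this holds with $\alpha=1$;
- *EF1* if, for all $i,j$ with $X_j\neq\emptyset$, some $g\in X_j$ satisfies $v_i(X_i)\ge v_i(X_j-g)$;
- *EFL* if, for all $i,j$ with $|X_j|\ge2$, some $g\in X_j$ satisfies $v_i(X_i)\ge\max\{v_i(X_j-g),v_i(g)\}$.

The maximin share $\mathrm{MMS}_i$ is the maximum of $\min_j v_i(S_j)$ over partitions $(S_1,\dots,S_n)$ of $[m]$. The anyprice share $\mathrm{APS}_i$ is the largest $z$ for which some random bundle always has value at least $z$ to $i$ and contains each item with probability at most $1/n$. A uniformly random part of an optimal partition shows that $\mathrm{APS}_i\ge\mathrm{MMS}_i$. An allocation is *$\rho$-APS* if $v_i(X_i)\ge\rho\,\mathrm{APS}_i$ for all $i$.

The Nash welfare of $X$ is $\mathrm{NW}(X)=\prod_i v_i(X_i)^{1/n}$.

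### 2.2 From Partial Allocations to Complete Allocations

The next lemma lets us concentrate on partial allocations. It follows from the completion method of [GHL+23, FMP24], and Appendix A contains a proof.

**Lemma 2.1.** *Let the valuations be subadditive and let $X$ be a partial EFX allocation. Some complete allocation $X'$ is EFL and $\frac12$-EFX and satisfies $v_i(X'_i)\ge v_i(X_i)$ for all $i$.*

## 3 Shrinking and Rematching

This section applies to all monotone valuations. Fix a target $\tau_i\ge0$ for each agent. A set $S$ is *acceptable* to $i$ if $v_i(S)\ge\tau_i$ and $v_i(S)>0$.

**Definition 3.1 (Layouts and claims).** A *layout* $\mathcal R$ is a family of pairwise disjoint nonempty sets of items, called *lots*. A *claim* is a pair $(i,S)$ such that $S$ is acceptable to $i$. It is *available* in $\mathcal R$ if $S$ is contained in a lot, which is then unique.

We fix two kinds of strict orders, independently of the layout. Each agent *ranks* her claims, with more valuable sets ranked higher. All claims are also ordered by *priority*, with sets of fewer items having higher priority. Ties may be broken in any fixed way.

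> **Algorithm 1.** *Input:* a layout $\mathcal R$.
>
> While some agent has no standing claim and has an available claim that she has not yet made:
>
> 1. She makes her highest-ranked such claim.
> 2. If its lot has no standing claim, the new claim stands. Otherwise, the claim of higher priority stands and the other is *rejected*.
>
> *Output:* $X_i=S$ if $(i,S)$ stands, and $X_i=\emptyset$ if $i$ has no standing claim.

The algorithm terminates because no claim is made twice. An agent is *served* if she ends with a standing claim, and a lot is *occupied* if it ends with one. The numbers of served agents and occupied lots are equal. Every lot that receives a claim is occupied, and its standing claim has the highest priority among those made in it.

**Lemma 3.2.** *The output $X$ has the following properties.*

1. *If $i$ is not served, then every lot acceptable to $i$ is occupied.*
2. *If every agent with $\tau_i>0$ is served, then $X$ is EFX.*

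*Proof.* An agent who is not served has made all her available claims. This gives (1).

For (2), suppose that $v_i(X_j-g)>v_i(X_i)$ for some $g\in X_j$. Since $v_i(X_i)\ge\tau_i$, the pair $(i,X_j-g)$ is an available claim. Agent $i$ must have made it, because she ends with a smaller value. It has higher priority than $(j,X_j)$ and lies in the same lot, a contradiction. ∎

The next property is the reason for using this version of the procedure.

**Lemma 3.3 (Monotonicity).** *Let $\mathcal R\subseteq\mathcal R'$ be layouts, and let $X$ and $X'$ be the outputs of any two runs on them. Then $v_i(X'_i)\ge v_i(X_i)$ for all $i$.*

*Proof.* We show that if a claim available in $\mathcal R$ is rejected in the run on $\mathcal R'$, then it is also rejected in the run on $\mathcal R$.

Suppose not, and let $(i,S)$ be the first counterexample in the run on $\mathcal R'$. It is rejected in favor of a claim $(j,T)$ of higher priority in the same lot. This lot belongs to $\mathcal R$, so $(j,T)$ is also available in $\mathcal R$.

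All claims available in $\mathcal R$ that $i$ ranks above $(i,S)$ were rejected earlier in the run on $\mathcal R'$. By the choice of $(i,S)$, they are also rejected in the run on $\mathcal R$. Hence $i$ makes the claim $(i,S)$ in that run. For the same reason, $j$ makes the claim $(j,T)$ in that run. So $(i,S)$ is rejected there, a contradiction.

Now suppose that $X_i\neq\emptyset$. Then $(i,X_i)$ is never rejected in the run on $\mathcal R'$, so $i$ ends that run with this claim or a higher-ranked one. ∎

Taking $\mathcal R=\mathcal R'$ shows that the values, and hence the set of served agents, depend only on the layout. Deleting the unoccupied lots does not change them, since the same run remains valid.

## 4 Subadditive Valuations

We prove Theorem 1 in Section 4.1, Theorem 2 in Section 4.2, and Theorem 3 in Section 4.3. All valuations in this section are subadditive.

### 4.1 Partial Allocations

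For an agent with $\tau_i>0$, let
$$H_i=\{g: v_i(g)\ge\tau_i\}\qquad\text{and}\qquad n_i=n-|H_i|.$$
Call $i$ *demanding* if $\tau_i>0$ and $n_i\ge1$.

The following lemma is the core of the paper. For Theorem 1 we will take $Y$ and $A$ to be empty.

**Lemma 4.1.** *Let $Y$ be a partial EFX allocation, and let $A\subseteq[m]$ contain every bundle of $Y$ that has at least two items. Suppose that each demanding agent $i$ has a random set $Q_i\subseteq[m]\setminus(A\cup H_i)$ such that*
$$v_i(Q_i)\ge2\tau_i\ \text{ always},\qquad \Pr[g\in Q_i]\le\frac1{450\,n_i}\ \text{ for every item } g.$$
*Then some partial EFX allocation $X$ satisfies $v_i(X_i)\ge\max\{\tau_i,v_i(Y_i)\}$ for all $i$.*

We work under these hypotheses until Lemma 4.1 is proved.

**Permanent lots.** We break ties in favor of $Y$. Among her claims of equal value, agent $i$ ranks $(i,Y_i)$ first. Among claims of equal size, those of the form $(i,Y_i)$ have the highest priority.

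Run Algorithm 1 on the layout that consists of the nonempty bundles of $Y$ and one singleton for each remaining item. Define:

- $\mathcal P$, the family of occupied lots;
- $G$, the set of items outside the lots of $\mathcal P$;
- $U$, the set of agents with $\tau_i>0$ who are not served, and $r=|U|$.

**Claim 4.2.** *The following hold.*

1. *If $Y_i$ is acceptable to $i$, then $i$ gets value at least $v_i(Y_i)$ in every layout containing $\mathcal P$.*
2. *If $i\in U$, then $\{g\}\in\mathcal P$ for all $g\in H_i$, and $n_i\ge r$.*
3. *If $i\in U$ and $q\in\mathbb R_{\ge0}^G$, then some $Q\subseteq G$ has $v_i(Q)\ge2\tau_i$ and $q(Q)\le|q|/(448\,n_i)$.*

*Proof.* (1) By Lemma 3.3, it suffices to show that the run above rejects no claim of the form $(i,Y_i)$. Consider the first such rejection, in favor of $(j,T)$. The tie-breaking forces $T\subsetneq Y_i$, so $v_j(Y_j)\ge v_j(T)$ because $Y$ is EFX. Then $(j,Y_j)$ is an available claim that $j$ ranks above $(j,T)$. It must have been rejected earlier, a contradiction.

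(2) By (1), we have $v_i(Y_i)<\tau_i$. Since $Y$ is EFX, no $g\in H_i$ lies in a bundle of $Y$ with two or more items. So $\{g\}$ is a lot, and it is occupied by Lemma 3.2(1). Therefore $|H_i|\le|\mathcal P|\le n-r$.

(3) By (2), agent $i$ is demanding. The set $Q_i$ can meet only those lots of $\mathcal P$ that are singletons outside $H_i$, and there are at most $n-|H_i|=n_i$ of them. Hence $\Pr[Q_i\subseteq G]\ge449/450$. Conditioned on this event, each item lies in $Q_i$ with probability at most $1/(449\,n_i)$. The conditional expectation of $q(Q_i)$ is thus at most $|q|/(449\,n_i)$, and some outcome is as required. ∎

If $U$ is empty, the output on $\mathcal P$ proves Lemma 4.1, by Lemma 3.2(2) and Claim 4.2(1). Assume from now on that $r\ge1$.

**Bids.** The other lots will be cut from $G$. Set
$$D=nm\qquad\text{and}\qquad\varepsilon=(3/4)^7.$$
A *bid* is a vector in $\mathbb N^G$. A bid $b$ of agent $i$ *beats* a vector $p\in\mathbb N^G$ if
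$$v_i\big(\{g\in G: b(g)>p(g)\}\big)\ge\tau_i.$$
If $b$ beats $p$, then it beats every vector that is coordinatewise at most $p$.

**Claim 4.3.** *Each $i\in U$ has a distribution $\mu_i$ over bids with $|b|\le D/n_i$ such that, for every fixed $p\in\mathbb N^G$ with $|p|\le32D-m$,*
$$\Pr_{b\sim\mu_i}[\,b\text{ does not beat }p\,]\le\varepsilon.$$

*Proof.* Consider the following finite zero-sum game. The agent chooses a bid with $|b|\le D/(7n_i)$, and an opponent chooses $p$ with $|p|\le32D-m$. The agent wins if $b$ beats $p$. We show that she can win with probability at least $1/4$ against any given distribution of $p$.

Let $\tilde p$ be $p$ with $1$ added to every coordinate, so that $|\tilde p|\le32D$. Apply Claim 4.2(3) to $q=\mathbb E[\tilde p]$. It gives a set $Q$ with $v_i(Q)\ge2\tau_i$ and $\mathbb E[\tilde p(Q)]\le D/(14n_i)$. Call $p$ *cheap* if $\tilde p(Q)\le D/(7n_i)$. By Markov's inequality, $p$ is cheap with probability at least $1/2$.

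The agent draws an independent $p'$ from the opponent's distribution, conditioned on being cheap. She bids $p'(g)+1$ on each $g\in Q$ and zero elsewhere. The two sets
$$\{g\in Q:p'(g)\ge p(g)\}\qquad\text{and}\qquad\{g\in Q:p(g)\ge p'(g)\}$$
cover $Q$. By subadditivity, at least one of them has value at least $\tau_i$. Conditioned on $p$ being cheap, $p$ and $p'$ are independent and identically distributed, so the first set has value at least $\tau_i$ with probability at least $1/2$. The agent therefore wins with probability at least $1/4$.

By the minimax theorem, a single distribution over bids wins with probability at least $1/4$ against every fixed $p$. Let $\mu_i$ be the distribution of the sum of seven independent samples from it. The sum beats $p$ whenever one of the samples does. ∎

**Definition 4.4 (Tickets and profiles).** A *ticket* is a pair $s=(i,t)$ with $i\in U$ and $t\in\{1,\dots,16n_i\}$. Its *owner* is $i$, and it carries a bid $b_s$ of its owner.

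A *profile* is a vector $k\in\mathbb N^U$ with $\sum_{i\in U}k_i/n_i\le16$. It *activates* the $|k|$ tickets $(i,t)$ with $t\le k_i$. An active ticket *succeeds* if its bid beats the sum of the other active bids, and *fails* otherwise. Let $F(k)$ be the number of tickets that fail.

Draw the bids of all tickets independently, with $b_{(i,t)}\sim\mu_i$. Claim 4.3 bounds the expected number of failures. We need an exponential moment.

**Claim 4.5.** *Every profile $k$ satisfies $\mathbb E\big[(7/4)^{F(k)}\big]\le4^{\varepsilon|k|}$.*

*Proof.* Give each active ticket a second, independent bid from the same distribution, called its *ghost*. Among the $2|k|$ bids, call a bid *weak* if it does not beat the sum of the other $2|k|-1$. Let $F_1$ be the number of weak original bids, and let $F_2$ be the number of weak ghosts. Adding the ghosts only increases the competition, so $F(k)\le F_1$.

If one bid of agent $i$ is left out, the total size of the others is at most
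$$2\sum_{j\in U}k_j\frac D{n_j}-\frac D{n_i}\le32D-m.$$
By Claim 4.3, each ghost is weak with probability at most $\varepsilon$, conditioned on all the other bids. Hence $\mathbb E[F_2\mid\text{original bids}]\le\varepsilon|k|$. Jensen's inequality gives
$$\mathbb E\big[4^{-F_2}\mid\text{original bids}\big]\ge4^{-\varepsilon|k|}.\tag{1}$$

Next, swap the two bids of each ticket with probability $1/2$, independently across tickets. This preserves the joint distribution of the bids, and a bid remains weak or not weak when it is moved. Fix the $2|k|$ bids and average over the swaps. The quantity $(7/4)^{F_1}4^{-F_2}$ is then a product of independent factors, one for each ticket. The mean of a factor is

- $1$ if neither bid of the ticket is weak,
- $\frac12(\frac74+\frac14)=1$ if exactly one is weak,
- $\frac7{16}$ if both are weak.

It follows that $\mathbb E[(7/4)^{F_1}4^{-F_2}]\le1$. Since $F(k)$ is determined by the original bids, (1) yields
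$$4^{-\varepsilon|k|}\,\mathbb E\big[(7/4)^{F(k)}\big]\le\mathbb E\big[(7/4)^{F(k)}4^{-F_2}\big]\le1.\qquad∎$$

**Claim 4.6.** *The bids can be fixed so that, in every profile $k$ with $|k|\ge15r$, at least $|k|/5$ tickets succeed.*

*Proof.* Let $z=4^\varepsilon(4/7)^{4/5}$. By Claim 4.5 and Markov's inequality, $\Pr[F(k)>4|k|/5]\le z^{|k|}$. Since $15\varepsilon<2.003$ and $(7/4)^{12}>825$, we have
$$z^{15}<\frac{16.5}{825}=\frac1{50}.$$
Let $y=15/16$, which exceeds $z$. The probability that some profile violates the claim is at most
$$\sum_{k\in\mathbb N^U:\ |k|\ge15r}z^{|k|}\ \le\ \Big(\frac zy\Big)^{15r}\sum_{k\in\mathbb N^U}y^{|k|}\ =\ \Big(z^{15}\Big(\frac{16}{15}\Big)^{15}\cdot16\Big)^r\ <\ \Big(\frac{16e}{50}\Big)^r\ <\ 1.\qquad∎$$

**A simplex of layouts.** Fix bids as in Claim 4.6, and let
$$\Delta=\{\lambda\in\mathbb R_{\ge0}^U:|\lambda|=1\}.$$
At a point $\lambda\in\Delta$, agent $i$ uses her first $15n_i\lambda_i$ tickets, the last of them possibly in part. Formally, the *weight* of the ticket $s=(i,t)$ is
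$$x_s(\lambda)=\min\big\{1,\max\{0,\ 15n_i\lambda_i-t+1\}\big\}.$$
Its *lead* on an item $g\in G$ is
$$\ell_{s,g}(\lambda)=x_s(\lambda)b_s(g)-\sum_{s'\ne s}x_{s'}(\lambda)b_{s'}(g).$$
Each lead is a continuous, piecewise affine function of $\lambda$.

**Claim 4.7.** *There are thresholds $\gamma_{s,g}\in(0,1)$ such that, at every $\lambda\in\Delta$, at most $r-1$ pairs $(s,g)$ satisfy $\ell_{s,g}(\lambda)=\gamma_{s,g}$.*

*Proof.* Fix $r$ distinct pairs. Their leads define a piecewise affine map from $\Delta$ to $\mathbb R^r$. Since $\Delta$ has dimension $r-1$, the image has measure zero. Independent uniform thresholds therefore avoid this image with probability $1$. There are only finitely many choices of $r$ pairs. ∎

Fix such thresholds. A ticket $s$ is *tied* at $\lambda$ if $\ell_{s,g}(\lambda)=\gamma_{s,g}$ for some $g$. Define
$$W_s(\lambda)=\{g\in G:\ell_{s,g}(\lambda)>\gamma_{s,g}\},$$
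$$\mathcal R(\lambda)=\mathcal P\cup\{W_s(\lambda): s\text{ is not tied at }\lambda\text{ and }W_s(\lambda)\ne\emptyset\}.$$
At most one ticket has a positive lead on any item, so $\mathcal R(\lambda)$ is a layout. For $i\in U$, let $O_i$ be the set of points $\lambda$ such that $i$ is served in $\mathcal R(\lambda)$.

**Claim 4.8.** *Each $O_i$ is open in $\Delta$. Moreover, every $\lambda\in\Delta$ lies in $O_i$ for some $i$ with $\lambda_i>0$.*

*Proof.* Fix $\lambda$. For all $\lambda'$ close enough to $\lambda$, every ticket $s$ that is not tied at $\lambda$ is not tied at $\lambda'$ either, and $W_s(\lambda')=W_s(\lambda)$. Thus $\mathcal R(\lambda)\subseteq\mathcal R(\lambda')$. Lemma 3.3 now shows that each $O_i$ is open.

For the second statement, let $J=\{i:\lambda_i>0\}$. Choose $i^\star\in J$ with the smallest $n_i$, and write $\nu=n_{i^\star}$. By Claim 4.2(2), we have $n_i\ge r$ for all $i\in U$, and in particular $\nu\ge r$. Put $k_i=\lceil15n_i\lambda_i\rceil$. Then
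$$\sum_{i\in U}\frac{k_i}{n_i}\le15+\sum_{i\in U}\frac1{n_i}\le16\qquad\text{and}\qquad|k|\ge15\nu\ge15r.$$
So $k$ is a profile, and its active tickets are exactly those of positive weight. By Claim 4.6, at least $3\nu$ of them succeed.

At most $r$ active tickets have weight below $1$, and at most $r-1$ tickets are tied. Hence at least $\nu$ successful tickets have weight $1$ and are not tied. Let $s$ be one of them. Bids are integral and all weights are at most $1$. So on every item $g$ where $b_s$ exceeds the sum of the other active bids, we have $\ell_{s,g}(\lambda)\ge1>\gamma_{s,g}$. Thus $W_s(\lambda)$ is acceptable to the owner of $s$, who belongs to $J$.

We have found $\nu$ lots outside $\mathcal P$, each acceptable to some agent of $J$. By Claim 4.2(2), $\mathcal P$ contains another $|H_{i^\star}|=n-\nu$ lots that are acceptable to $i^\star$. Suppose that no agent of $J$ is served. Then all these $n$ lots are occupied, by Lemma 3.2(1). This means that all $n$ agents are served, a contradiction. ∎

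We can now prove the key lemma. We use the KKM lemma [KKM29] in the following form: if the sets $C_i\subseteq\Delta$, for $i\in U$, are closed, and every $\lambda\in\Delta$ lies in some $C_i$ with $\lambda_i>0$, then the sets $C_i$ have a common point.

*Proof of Lemma 4.1.* Let $h_i(\lambda)$ be the distance from $\lambda$ to $\Delta\setminus O_i$, or $1$ if that set is empty. The function $h_i$ is continuous, and it is positive exactly on $O_i$. By Claim 4.8 and compactness,
$$\eta=\min_{\lambda\in\Delta}\ \max_{i\in U}\ \lambda_ih_i(\lambda)>0.$$
The closed sets $C_i=\{\lambda:\lambda_ih_i(\lambda)\ge\eta\}\subseteq O_i$ satisfy the hypothesis of the KKM lemma. Let $\lambda^\star$ be a common point, and let $X$ be the output of Algorithm 1 on $\mathcal R(\lambda^\star)$.

Every agent of $U$ is served, by the choice of $\lambda^\star$. Every other agent with $\tau_i>0$ is served in $\mathcal P$, and hence in $\mathcal R(\lambda^\star)$ by Lemma 3.3. So $v_i(X_i)\ge\tau_i$ for all $i$, and $X$ is EFX by Lemma 3.2(2).

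If $Y_i$ is acceptable to $i$, then $v_i(X_i)\ge v_i(Y_i)$ by Claim 4.2(1). Otherwise $v_i(Y_i)\le\tau_i\le v_i(X_i)$. ∎

To apply Lemma 4.1, we cut the bundles that define the anyprice share into pieces.

**Lemma 4.9.** *Let $w$ and $L$ be positive integers, and let $i$ be a demanding agent with $\mathrm{APS}_i\ge(w+1)L\tau_i$. Then some random set $Q_i\subseteq[m]\setminus H_i$ always has value at least $w\tau_i$ to $i$, and contains each item with probability at most $1/(Ln_i)$.*

*Proof.* Let $S$ be a random bundle as in the definition of $\mathrm{APS}_i$. It avoids $H_i$ with probability at least $1-|H_i|/n=n_i/n$. Condition on this event. Each item now lies in $S$ with probability at most $1/n_i$.

Repeatedly remove from $S$ an inclusion-minimal subset of value at least $w\tau_i$. Every item of $S$ is worth less than $\tau_i$, so each removed piece is worth less than $(w+1)\tau_i$. After $t\le L-1$ removals, subadditivity leaves value at least
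$$\mathrm{APS}_i-t(w+1)\tau_i\ge(w+1)\tau_i.$$
We therefore obtain $L$ disjoint pieces. Let $Q_i$ be one of them, chosen uniformly at random. ∎

*Proof of Theorem 1.* Set $\tau_i=\mathrm{APS}_i/1350$. Apply Lemma 4.9 with $w=2$ and $L=450$ to each demanding agent. Then apply Lemma 4.1 with $A=\emptyset$ and all bundles of $Y$ empty. ∎

### 4.2 Nash Welfare

We now reserve some items for an allocation $Y$ of high Nash welfare. The following discrete form of consensus halving [SS03] is proved in Appendix A.

**Lemma 4.10.** *Given $d$ monotone set functions on $[m]$, there is a partition $(A,B,C)$ of $[m]$ with $|C|\le d$ such that each of the functions $f$ satisfies $f(B\cup C)\ge f(A)$ and $f(A\cup C)\ge f(B)$.*

We also use a theorem of Barman and Suzuki.

**Lemma 4.11 ([BS24]).** *Let the valuations be subadditive, and let $\mathcal F$ be a downward-closed family of sets of items. Call an allocation feasible if all its bundles lie in $\mathcal F$. Then some feasible partial EFX allocation has at least half of the largest Nash welfare of a feasible allocation.*

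*Proof of Theorem 2.* Set $\tau_i=\mathrm{APS}_i/4500$, and let $X^\star$ maximize the Nash welfare. For each demanding agent $i$, take $Q_i$ from Lemma 4.9 with $w=4$ and $L=900$, and define
$$f_i(S)=\Pr[\,v_i(Q_i\cap S)\ge2\tau_i\,].$$
For each agent $j$, define $u_j(S)=v_j(X_j^\star\cap S)$. Applying Lemma 4.10 to all these functions gives a partition $(A,B,C)$ with $|C|\le2n$.

*Shares.* Since $v_i(Q_i)\ge4\tau_i$, subadditivity gives $f_i(A)+f_i(B\cup C)\ge1$. Hence $f_i(B\cup C)\ge1/2$. Consider the random set $Q_i\setminus A$, conditioned on its value being at least $2\tau_i$. It avoids $A\cup H_i$ and contains each item with probability at most $1/(450\,n_i)$, as Lemma 4.1 requires.

*Welfare.* For each $j$,
$$v_j(X_j^\star)\le u_j(A\cup C)+u_j(B)\le2u_j(A\cup C).$$
Let $c_j=|X_j^\star\cap C|$. Let $Z_j$ be the set that $j$ values most among $X_j^\star\cap A$ and the $c_j$ singletons of $X_j^\star\cap C$. By subadditivity,
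$$v_j(Z_j)\ge\frac{v_j(X_j^\star)}{2(1+c_j)}.$$
Since $\sum_jc_j\le2n$, the AM–GM inequality gives $\mathrm{NW}(Z)\ge\mathrm{NW}(X^\star)/6$.

Apply Lemma 4.11 to the family of all subsets of the sets $Z_j$. We obtain a partial EFX allocation $Y$ with $\mathrm{NW}(Y)\ge\mathrm{NW}(X^\star)/12$. Every bundle of $Y$ with at least two items lies in $A$. Lemma 4.1 now gives the required allocation. ∎

### 4.3 Complete Allocations

*Proof of Theorem 3.* Apply Lemma 2.1 to the allocations of Theorems 1 and 2. No agent's value decreases, so the share and Nash welfare guarantees are preserved. ∎

## 5 Impossibility Results

Without subadditivity, EF1 can rule out every positive fraction of the maximin share, even when the full share is attainable.

*Proof of Theorem 4.* Arrange nine items in a $3\times3$ grid. Let $T$ consist of the items of the first column that lie in the second and third rows. There are three agents.

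- Agent 1 has value $1$ for sets that contain a row, and $0$ for all other sets.
- Agent 2 has value $2$ for sets that contain at least two items of the first row, and $1$ for all other nonempty sets.
- Agent 3 has value $1$ for sets that contain a column or contain $T$, and $0$ for all other sets.

Each maximin share equals $1$. Giving the first row to agent 1, the set $T$ to agent 3, and the remaining items to agent 2 is therefore $1$-MMS.

Consider any allocation in which agents 1 and 3 have positive value. Agent 1 holds a row, so agent 3 cannot hold a column and must hold $T$. The row of agent 1 is then the first one, and agent 2 has value at most $1$. After the deletion of any one item, the bundle of agent 1 is still worth $2$ to agent 2. So the allocation is not EF1. ∎

## Appendix A: Proofs from Sections 2 and 4

*Proof of Lemma 2.1.* While some agent strictly prefers an unallocated item to her bundle, give her that item alone and release her bundle. Her value rises, and a singleton cannot cause an EFX violation. The process therefore ends with an EFX allocation in which nobody prefers an unallocated item to her bundle.

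Now assign the remaining items one at a time. Before each assignment, rotate bundles along cycles of the envy graph until some bundle is unenvied, and add the item to that bundle [LMMS04]. No agent's value ever decreases.

Fix an agent $i$ and a final bundle $S$. If $S$ received no item in the second phase, then $v_i(T)\le v_i(X'_i)$ for every $T\subsetneq S$. This implies both required conditions. Otherwise, let $g$ be the last item added to $S$. Then $v_i(S-g)\le v_i(X'_i)$ and $v_i(g)\le v_i(X'_i)$, which is the EFL condition. Subadditivity gives $v_i(S)\le2v_i(X'_i)$, which implies the $\frac12$-EFX condition. ∎

*Proof of Lemma 4.10.* Identify item $g$ with the interval $[g-1,g]$. Given a point $x$ on the unit sphere of $\mathbb R^{d+1}$, cut $[0,m]$ into consecutive intervals of lengths $mx_1^2,\dots,mx_{d+1}^2$. Give the $t$-th interval the sign of $x_t$. Let $y_g(x)$ be the length of the positive part of item $g$. Then $y(x)$ is continuous in $x$, and $y(-x)=\mathbf 1-y(x)$.

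For a set function $f$, let $\hat f(y)$ be its expected value on a random set that contains each item $g$ independently with probability $y_g$. By the Borsuk–Ulam theorem, every continuous map from this sphere to $\mathbb R^d$ agrees on some antipodal pair. Hence some $y=y(x)$ satisfies $\hat f(y)=\hat f(\mathbf 1-y)$ for all $d$ functions.

Let $A=\{g:y_g=1\}$ and $B=\{g:y_g=0\}$, and let $C$ contain the other items. Each item of $C$ has one of the $d$ cuts in its interior, so $|C|\le d$. By monotonicity,
$$f(A)\le\hat f(y)\le f(A\cup C)\qquad\text{and}\qquad f(B)\le\hat f(\mathbf 1-y)\le f(B\cup C).$$
The two middle terms are equal, which gives both inequalities. ∎
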